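\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\Pol}{\mathcal{P}}
\newcommand{\br}[1]{\langle #1\rangle}
\DeclareMathOperator{\card}{card}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title[Leja points and the Bernstein problem]{Leja points and the regular part\\ of the Bernstein approximation problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bernstein's problem of 1924 is to decide for which weights $w$ on $\R$ the polynomials are dense in $C^0_w$. Borichev and Sodin settled its singular part in 1998. The remaining, regular part reduces to weights that are locally bounded away from zero. For these weights we give a constructive criterion, which also yields the rate of approximation. Choose $x_n$ greedily, as a maximum point of $w(x)\prod_{j<n}|x-x_j|$. Under a mild local condition on $w$, which requires no symmetry, monotonicity or convexity, the polynomials are dense if and only if this sequence is dense in $\R$, and if and only if $\sigma_n=\sum_{j<n}(1+x_j^2)^{-1}\to\infty$. With Fekete points in place of the greedy points no condition is needed. In the dense case the error of best approximation of $1/(x-z)$ is $\exp(-(|\im z|+o(1))\sigma_n)$. If $w$ is continuous, the error for the class $|f^{(r)}|\le1$ is asymptotic to $K_r\sigma_n^{-r}\max w$, where $K_r$ is Favard's constant.
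\end{abstract}
\maketitle

\section{Introduction}

By a \emph{weight} we mean an upper semi-continuous function $w:\R\to[0,\infty)$ such that the set $S_w=\{w>0\}$ is unbounded and $|x|^kw(x)\to0$ as $|x|\to\infty$ for every $k$. We write $\W$ for the set of all weights and $\W^+$ for the set of weights that have a positive lower bound on each compact interval. The space $C^0_w$ consists of the continuous functions $f$ with $wf\to0$ at infinity, and it carries the seminorm $\|f\|_w=\sup_\R w|f|$. Let $\Pol$ be the set of polynomials, and put
\[
E_n(f)=\inf_{\deg p<n}\|f-p\|_w,\qquad k_z(x)=\frac1{x-z},\qquad \br z=2+|z|.
\]
Functions and polynomials may be complex valued.

S.~Bernstein \cite{bern} posed the problem of describing the weights for which $\Pol$ is dense in $C^0_w$. The general answers found in the 1950s are of two kinds (see \cite{koo,lub,mer}). Those of Akhiezer and Bernstein, Pollard, and Mergelyan involve a supremum over all polynomials in a weighted unit ball. The other kind asks for an entire function.

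\begin{thmx}[L.~de~Branges \cite{db}; see \cite{bs} for semi-continuous weights]\label{tha}
For $w\in\W$, the set $\Pol$ fails to be dense in $C^0_w$ exactly when some real transcendental entire function $B$ of zero exponential type has only simple zeros, all of them in $S_w$, and satisfies
\[
\sum_{B(\lambda)=0}\frac1{w(\lambda)|B'(\lambda)|}<\infty .
\]
\end{thmx}

We shall need two classical facts.

\begin{thmx}[S.~Mergelyan \cite{mer}; see also {\cite[Ch.~VI]{koo}}]\label{thb}
Let $w\in\W^+$.

{\rm(a)} If $\Pol$ is dense in $C^0_w$, then it is dense in $C^0_{(1+x^2)^kw}$ for every $k\ge0$.

{\rm(b)} If $\Pol$ is not dense in $C^0_w$, then for each $\varepsilon>0$ there is $C_\varepsilon$ such that $|p(z)|\le C_\varepsilon e^{\varepsilon|z|}\|p\|_w$ for all $p\in\Pol$ and $z\in\C$.
\end{thmx}

A weight $w\in\W$ is called \emph{regular} if the conclusion of Theorem~\ref{thb}(a) holds for it. It is called \emph{singular} if $\Pol$ is dense in $C^0_w$ but $w$ is not regular. A.~Borichev and M.~Sodin \cite{bs} described all singular weights. The study of regular weights reduces to the class $\W^+$.

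\begin{thmx}[M.~Sodin \cite{sod}]\label{thc}
The sum of a regular weight and $e^{-\delta|x|}$, $\delta>0$, is regular.
\end{thmx}

A.~Bakan and J.~Prestin \cite{bp} showed further that every regular weight has a positive regular majorant of class $C^\infty$, and they recorded that the regular part of Bernstein's problem remains open. What is missing is a way to decide density from the weight itself. Theorem~\ref{tha}, like A.~Poltoratski's version of it for sequences \cite{polt}, does not say where to look for the zeros. The explicit test $\int\log w(x)\,(1+x^2)^{-1}dx=-\infty$ applies to even weights with $-\log w(e^t)$ convex \cite{car}, and even monotone weights cannot be reduced to that case by taking the convex minorant \cite{bor}.

The published results on the rate of approximation also assume regular behaviour of $\log w$. See \cite{kon} for estimates of $E_n(k_z)$ that continue work of Mergelyan, \cite{lub} for Jackson theorems, and \cite{gan} for exact constants.

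We answer both questions by means of points computed directly from $w$. For a finite set $X\subset\R$ and $\xi\in X$, put
\[
B_X(z)=\prod_{\eta\in X}(z-\eta),\qquad
L_{X,\xi}(z)=\frac{B_X(z)}{B_X'(\xi)(z-\xi)},\qquad
\sigma(X)=\sum_{\eta\in X}\frac1{1+\eta^2}.
\]

\begin{definition}
A \emph{Leja sequence} of $w$ is a sequence $x_0,x_1,\dots$ in which each $x_n$ is a maximum point on $\R$ of the function
\[
w(x)\prod_{j<n}|x-x_j| .
\]
A finite set $X\subset S_w$ is an \emph{almost Fekete set} of $w$ if no replacement of a single point multiplies
\[
V(X)=\prod_{\xi\in X}w(\xi)\prod_{\xi,\eta\in X,\ \xi<\eta}(\eta-\xi)
\]
by more than $2$. This is the same as
\begin{equation}\label{fek}
w(x)|L_{X,\xi}(x)|\le2w(\xi),\qquad x\in\R,\ \xi\in X .
\end{equation}
\end{definition}

Leja and Fekete points are standard in potential theory \cite{lej,st}. Every weight has a Leja sequence, and its terms are distinct. Ties may be broken in any way. Since $V$ is bounded on $n$-point sets, finitely many replacements lead from any $n$ points of $S_w$ to an almost Fekete set.

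\begin{definition}
A weight $w$ is \emph{tame} if there are an integer $M\ge1$ and a set $\Sigma\subset\R$, possibly empty, with the following properties.

(i) Distinct points $y,y'\in\Sigma$ satisfy $|y-y'|\ge\br y^{-M}$.

(ii) Each $x\notin\Sigma$ lies in a closed interval of length $\br x^{-M}$ on which $w\ge\br x^{-M}w(x)$.
\end{definition}

For example, $e^{-Q}$ is tame if $Q$ is locally Lipschitz and $Q'$ grows at most polynomially. A weight in $\W^+$ that is monotone near $+\infty$ and near $-\infty$ is tame. So is an arbitrary weight carried by a set satisfying (i), such as $\{\pm n^a:n\ge1\}$ with $a>0$. Adding $e^{-|x|}$ to a weight preserves tameness.

A Leja point is optimal only at the moment when it is chosen. The next lemma shows that, for every weight, later choices spoil its optimality only by a local factor.

\begin{lemma}\label{lm1}
Let $(x_j)$ be a Leja sequence of $w\in\W$, and let $X_n=\{x_0,\dots,x_{n-1}\}$. Let $m<n$ and $\delta>0$, and let $k$ be the number of indices $j$ with $m<j<n$ and $|x_j-x_m|<\delta$. Then
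\[
w(x)|L_{X_n,x_m}(x)|\le2^{k+2}\max\Bigl(1,\frac{|x-x_m|}\delta\Bigr)\,w(x_m),\qquad x\in\R .
\]
\end{lemma}

The proof runs through the sequence backwards, changing the points of comparison on the way. This idea is due to V.~Andrievskii and F.~Nazarov \cite{an}, who used it for unweighted Leja points of compact sets. For weighted Leja points of Freud weights, a subexponential bound on the Lebesgue constants was proved in \cite{jwz}.

For a sequence of sets $X_n\subset\R$ with $\card X_n=n$, we write
\[
\sigma_n=\sigma(X_n),\qquad s_n=1+\sigma_n .
\]
We call the sequence \emph{admissible} for $w$ if there are $C_0>0$ and an integer $N\ge0$ such that
\begin{equation}\label{adm}
w(x)|L_{X_n,\xi}(x)|\le C_0\,s_n^N\br x^N\br\xi^Nw(\xi),\qquad x\in\R,\ \xi\in X_n,\ n\ge1 .
\end{equation}
It is essential that \eqref{adm} contains no power of $n$, since $E_n(k_z)$ may tend to zero more slowly than any such power. Almost Fekete sets are admissible by \eqref{fek}.

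\begin{lemma}\label{lm2}
The initial segments of a Leja sequence of a tame weight $w\in\W^+$ are admissible.
\end{lemma}

\begin{lemma}\label{lm3}
Let $(X_n)$ be admissible for $w\in\W^+$. Then $E_n(k_i)\ge e^{-Cs_n}$, with $C$ independent of $n$. Along every subsequence on which $\sigma_n\to\infty$, we have
\begin{equation}\label{main}
\frac{\card(X_n\cap I)}{\sigma_n}\to\frac{|I|}\pi,\qquad
\frac{\log E_n(k_z)}{\sigma_n}\to-|\im z|
\end{equation}
for each bounded interval $I$ and each $z\in\C\setminus\R$.
\end{lemma}

These lemmas give the main result.

\begin{theorem}\label{th1}
Let $w\in\W^+$. Let $X_n$ be almost Fekete sets with $n$ points or, if $w$ is tame, the initial segments of a Leja sequence. If $\Pol$ is not dense in $C^0_w$, then $\sigma_n$ is bounded. If $\Pol$ is dense, then $\sigma_n\to\infty$ and \eqref{main} holds.

In particular, for a tame $w\in\W^+$ and any one of its Leja sequences,
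\[
\Pol\text{ is dense in }C^0_w
\iff\sum_{n=0}^\infty\frac1{1+x_n^2}=\infty
\iff\{x_n\}\text{ is dense in }\R ,
\]
and $|x_n|\to\infty$ when these conditions fail.
\end{theorem}

\begin{proof}
The sets are admissible by \eqref{fek} or by Lemma~\ref{lm2}. If $\Pol$ is dense, then $E_n(k_i)\to0$. Lemma~\ref{lm3} then gives $\sigma_n\to\infty$, and hence \eqref{main}. If $\sigma_n$ is unbounded, the same lemma shows that every $k_z$ with $z\notin\R$ lies in the closure of $\Pol$. These functions span a dense subspace of $C_0(\R)$, and therefore of $C^0_w$. So $\Pol$ is dense.

For a Leja sequence, $\sigma_n$ is a partial sum of the series. If the series diverges, the sequence meets every interval by \eqref{main}. If it converges, then $|x_n|\to\infty$.
\end{proof}

We obtain a criterion for the whole regular part of Bernstein's problem.

\begin{corollary}\label{cor1}
Let $w\in\W$ be arbitrary, and let $X_n$ be almost Fekete sets with $n$ points of the weight $v=w+e^{-|x|}$. Then $w$ is regular if and only if $\sigma(X_n)\to\infty$. A tame $w$ is regular if and only if a Leja sequence of $v$ is dense in $\R$.
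\end{corollary}

\begin{proof}
Density passes to smaller weights, because compactly supported functions are dense in every space $C^0_w$. Thus, by Theorems~\ref{thb}(a) and~\ref{thc}, $w$ is regular exactly when $\Pol$ is dense in $C^0_v$. Apply Theorem~\ref{th1} to $v\in\W^+$.
\end{proof}

When density fails, the greedy rule finds the zeros required in Theorem~\ref{tha}.

\begin{corollary}\label{cor2}
Let $w\in\W^+$ be tame, and suppose that $\Pol$ is not dense in $C^0_w$. Then every Leja sequence of $w$, with finitely many points added, is the zero set of a function $B$ as in Theorem~\ref{tha}.
\end{corollary}

By \eqref{main}, polynomials of degree less than $n$ behave locally like entire functions of exponential type $\sigma_n$. The next theorem shows that this holds with exact constants. For $r\ge1$, let $\mathcal F_r$ be the class of real functions $f$ on $\R$ such that $f^{(r-1)}$ is Lipschitz with constant $1$. The Favard constants are
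\[
K_r=\frac4\pi\sum_{j=0}^\infty\frac{(-1)^{j(r+1)}}{(2j+1)^{r+1}},\qquad K_1=\frac\pi2 .
\]

\begin{theorem}\label{th2}
Let $w$ be any positive continuous weight for which $\Pol$ is dense in $C^0_w$, and let $\sigma_n$ be as in Theorem~\ref{th1}. Then, for every $r\ge1$,
\[
\lim_{n\to\infty}\ \sigma_n^r\sup_{f\in\mathcal F_r}E_n(f)=K_r\max_\R w .
\]
\end{theorem}

For the classical weights, $\sigma_n$ can be evaluated.

\begin{corollary}\label{cor3}
Let $w=e^{-Q}$, where $Q$ is even and continuous, $Q(0)=0$, and $xQ'(x)$ is continuous and strictly increasing from $0$ to $\infty$ on $(0,\infty)$. Define the Mhaskar--Rakhmanov--Saff numbers $a_t$ by
\[
t=\frac2\pi\int_0^{a_t}\frac{yQ'(y)}{\sqrt{a_t^2-y^2}}\,dy,\qquad t>0 .
\]
Then $\sigma_n\to\infty$ if and only if $\int_1^\infty dt/a_t=\infty$, and in that case $\sigma_n\sim\int_1^ndt/a_t$.
\end{corollary}

For instance, $w=e^{-|x|}$ has $a_t=\pi t/2$, so that
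\[
E_n(k_z)=n^{-2|\im z|/\pi+o(1)},\qquad \sup_{f\in\mathcal F_1}E_n(f)\sim\frac{\pi^2}{4\log n}.
\]

The closest relative of Theorem~\ref{th1} known to us is P.~Borwein's theorem \cite{borw}. It relates the density of a Markov system on a compact interval to the gaps between the zeros of its Chebyshev polynomials, which are found by solving a minimax problem in each degree. Our criterion is an algorithm followed by a series test, not a closed formula in $w$. Its greedy form is proved only for tame weights. Tameness is used only to separate the Leja points, and we leave open whether it can be omitted.

\section{Auxiliary Results}

In this section $X\subset\R$ is a finite non-empty set, and
\[
B=B_X,\qquad s=1+\sigma(X),\qquad A=A(X)=\sum_{\xi\in X}\frac\xi{1+\xi^2}.
\]
We often use the fact that $[-R,R]$ contains at most $(1+R^2)s$ points of $X$.

\begin{lemma}\label{lm4}
With an absolute constant $C$,
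\[
|B(i)|\le e^{Cs}\max_{[-1,1]}|B|,\qquad
|B(z)|\le|B(i)|\exp\bigl(\tfrac12s|z|^2+|A||z|\bigr),\quad z\in\C .
\]
\end{lemma}

\begin{proof}
The mean of $\log(|x-\xi|/|i-\xi|)$ over $x\in[-1,1]$ is continuous in $\xi$ and is $O(\xi^{-2})$ at infinity. It is therefore at least $-C/(1+\xi^2)$, and summation over $X$ gives the first inequality. The second follows by summing
\[
\log\frac{|z-\xi|^2}{1+\xi^2}\le\frac{|z|^2-1-2\xi\re z}{1+\xi^2}. \qedhere
\]
\end{proof}

\begin{lemma}\label{lm5}
Let $K\ge1$. Suppose that $\xi_0\in X\cap[-K,K]$ and that $|L_{X,\xi_0}|\le e^{Ks}$ on $[\xi_0-1,\xi_0+1]$. Then $|A|\le Cs$, where $C$ depends only on $K$.
\end{lemma}

\begin{proof}
For $\xi\ne\xi_0$ and either choice of sign,
\[
\int_0^1\log\Bigl|\frac{\xi_0\pm t-\xi}{\xi_0-\xi}\Bigr|\,dt\ge\mp\frac{\xi}{2(1+\xi^2)}-\frac C{1+\xi^2}.
\]
Indeed, for $|\xi-\xi_0|<2$ the integral is bounded below. For the other $\xi$ it equals $\mp\frac12(\xi-\xi_0)^{-1}+O((\xi-\xi_0)^{-2})$. Summing over $X\setminus\{\xi_0\}$, we get $Ks\ge\mp A/2-Cs$.
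\end{proof}

The next lemma is a Markov inequality in which $s$ takes the place of the degree.

\begin{lemma}\label{lm6}
Suppose that $|A|\le Ks$, where $K\ge1$. Let $J$ be a closed interval of length $\ell\in(0,1]$, and let $x\in J$. Then
\[
|B'(y)|\le\frac C\rho\max_J|B|\quad\text{for}\quad|y-x|\le\rho:=c\,\ell\br x^{-6}s^{-3},
\]
where $C,c>0$ depend only on $K$.
\end{lemma}

\begin{proof}
Write $B=qg$, where $q$ is the monic polynomial whose zeros are the points $\xi\in X$ with $|\xi-x|<2$. Put $T=(K+2)\br x^2s$. Then $\deg q\le2\br x^2s\le T$. If $|z-x|\le1$ and $\xi$ is a zero of $g$, then $|z-\xi|\ge1$ and
\[
\Bigl|\frac1{z-\xi}+\frac\xi{1+\xi^2}\Bigr|
=\frac{|1+z^2+(\xi-z)z|}{|z-\xi|(1+\xi^2)}\le\frac{\br x^2}{1+\xi^2}.
\]
Hence $|g'/g|\le\br x^2s+|A|+\frac12\deg q\le T$ in this disc. It follows that $e^{-1}\le|g(z)/g(x)|\le e$ for $|z-x|\le1/T$.

Let $J'\subset J$ be an interval of length $\ell/T$ containing $x$. The Green function of $\C\setminus J'$ with pole at infinity is $O(1/T)$ within distance $|J'|/T^2$ of $J'$. By the Bernstein--Walsh inequality, $|q|\le C\max_{J'}|q|$ there. Therefore $|B(z)|\le C\max_J|B|$ for $|z-x|\le\ell/T^3$. Cauchy's estimate gives the assertion with $\rho=\ell/(2T^3)$.
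\end{proof}

Finally, we recall the Favard--Akhiezer--Krein theorem on the line.

\begin{thmx}[see {\cite[Ch.~V]{akh}}]\label{thd}
For $f\in\mathcal F_r$ and $\lambda>0$, there is an entire function $g$ of exponential type at most $\lambda$ such that $|f-g|\le K_r\lambda^{-r}$ on $\R$.
\end{thmx}

\section{Proof of Lemmas \ref{lm1} and \ref{lm2}}

Write $B_t(x)=\prod_{j<t}(x-x_j)$.

\subsection{}
We prove Lemma~\ref{lm1}. After a translation, $x_m=0$. For $m<t\le n$, put
\[
h_t(y)=\frac{w(y)|B_t(y)|}{w(0)|B_t'(0)|},\qquad y\in\R .
\]
The definition of a Leja sequence gives
\begin{equation}\label{h}
h_{m+1}(y)\le|y|,\qquad h_t(y)\le h_t(x_t),\qquad h_{t+1}(y)=h_t(y)\,|1-y/x_t| ,
\end{equation}
the last two for $m<t<n$. We have to estimate $h_n(x)/|x|$ for $x\ne0$. By symmetry we may assume that $x>0$.

For $a,b\ge0$ with $a+b>0$, consider the geometric mean
\[
H_t(a,b)=h_t(-1/a)^{a/(a+b)}\,h_t(1/b)^{b/(a+b)},
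\]
in which a factor with exponent zero is omitted. Suppose that $x_t>0$, and put
\[
c=1/x_t,\qquad b'=\max(b,c),\qquad u=\frac{a+b'}{a+b}\ge1 .
\]
By \eqref{h} and the inequality between the geometric and arithmetic means,
\[
H_{t+1}(a,b)\le\frac{(a+c)+|b-c|}{a+b}\,H_t(a,b)=(2u-1)H_t(a,b).
\]
Moreover, $H_t(a,b)\le H_t(a,b')$. Indeed, if $b'\ne b$, then $h_t(1/b')$ is the maximum of $h_t$, and passing from $b$ to $b'$ does not decrease the exponent of that factor. Thus
\begin{equation}\label{step}
H_{t+1}(a,b)\le(2u-1)H_t(a,b').
\end{equation}
If $x_t<0$, the same holds with $c=1/|x_t|$ and with the roles of $a$ and $b$ exchanged.

Start from $H_n(0,1/x)=h_n(x)$ and apply \eqref{step} for $t=n-1,\dots,m+1$. This produces numbers $u_t\ge1$ and a final pair $(a^*,b^*)$, with $\prod u_t=(a^*+b^*)x$. By \eqref{h} and the inequality of the means, $H_{m+1}(a^*,b^*)\le2/(a^*+b^*)$. Consequently,
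\begin{equation}\label{prod}
\frac{h_n(x)}x\le2\prod_{t=m+1}^{n-1}\Bigl(2-\frac1{u_t}\Bigr)\le2\prod_{t=m+1}^{n-1}\min(2,u_t).
\end{equation}
The indices with $|x_t|<\delta$ contribute at most $2^k$ to the last product. For the other indices we follow the quantity
\[
D=\min(a,1/\delta)+\min(b,1/\delta).
\]
It starts at $\min(1/x,1/\delta)$, never decreases, and never exceeds $2/\delta$. A step with $|x_t|\ge\delta$ multiplies it by at least $u_t$. To see this, suppose that the step replaces $b$ by $b'>b$. Then $b'\le1/\delta$, and the ratio $(a+b')/(a+b)$ does not decrease when $a$ is replaced by $\min(a,1/\delta)$. So these indices contribute at most $2\max(1,x/\delta)$ to \eqref{prod}. Lemma~\ref{lm1} follows.

\subsection{}
We prove Lemma~\ref{lm2}. Constants may depend on $w$ and $x_0$. Apply Lemma~\ref{lm1} with $m=0$ and $\delta=1$. Then $k\le Cs_n$. Since $w$ is bounded below on $[x_0-1,x_0+1]$, we get $|L_{X_n,x_0}|\le e^{Cs_n}$ on that interval. By Lemma~\ref{lm5},
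\begin{equation}\label{bal}
|A(X_n)|\le Cs_n,\qquad n\ge1 .
\end{equation}

Let $j\ge1$ and $x_j\notin\Sigma$, and put $\ell=\br{x_j}^{-M}$. There is an interval $J\ni x_j$ of length $\ell$ on which $w\ge\ell w(x_j)$. Since $x_j$ maximizes $w|B_j|$, we have $|B_j|\le|B_j(x_j)|/\ell$ on $J$. Lemma~\ref{lm6} gives $|B_j'|\le C|B_j(x_j)|/(\ell\rho)$ within distance $\rho$ of $x_j$. Therefore $B_j$ has no zero within distance $c\ell\rho$ of $x_j$, that is,
\begin{equation}\label{sep}
|x_j-x_m|\ge c\br{x_j}^{-2M-6}s_j^{-3},\qquad m<j,\quad x_j\notin\Sigma .
\end{equation}

Now fix $m<n$, and take $\delta=c_1\br{x_m}^{-2M-6}s_n^{-3}$ with a small constant $c_1>0$. If $m<j<n$ and $|x_j-x_m|<\delta$, then $\br{x_j}\le2\br{x_m}$ and $s_j\le s_n$, so \eqref{sep} forces $x_j\in\Sigma$. By the separation of $\Sigma$, there is at most one such $j$. Lemma~\ref{lm1} with $k\le1$ yields
\[
w(x)|L_{X_n,x_m}(x)|\le Cs_n^3\br x\br{x_m}^{2M+7}w(x_m),
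\]
which proves Lemma~\ref{lm2}.

\section{Proof of Lemma \ref{lm3}}\label{s4}

Constants in this section may depend on $w$, $C_0$ and $N$, but not on $n$. We write $s=s_n$ and
\[
P_n=B_{X_n}\big/\max_{[-1,1]}|B_{X_n}| .
\]

\subsection{}
Apply \eqref{adm} at a point $x\in[-1,1]$ where $|P_n(x)|=1$. This gives
\begin{equation}\label{der}
\frac1{|P_n'(\xi)|}\le Cs^N\br\xi^{N+1}w(\xi),\qquad\xi\in X_n .
\end{equation}
Since $\br\xi^{N+1}w(\xi)\le C/(1+\xi^2)$, the partial fraction expansion of $1/P_n$ shows that
\begin{equation}\label{low}
|P_n(z)|\ge cs^{-N-1}\dist(z,X_n),\qquad z\in\C .
\end{equation}

We claim that every polynomial $q$ with $\deg q\le n$ and $w(x)|q(x)|\le\br x^3$ on $\R$ satisfies
\begin{equation}\label{maj}
|q(z)|\le C\br z^{N+6}\Bigl(1+\frac{s^{N+2}|P_n(z)|}{|\im z|}\Bigr),\qquad z\notin\R .
\end{equation}
For $j=1,\dots,N+6$, choose $t_j\in[3j,3j+1]$ with $\dist(t_j,X_n)\ge c/s$. Write
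\[
q(z)=q_0(z)+q_1(z)\prod_{j=1}^{N+6}(z-t_j),\qquad\deg q_0<N+6 .
\]
The values $q(t_j)$ are bounded and the $t_j$ are at least $2$ apart, so the coefficients of $q_0$ are bounded. For $\xi\in X_n$ we have $\prod|\xi-t_j|\ge c\br\xi^{N+6}/s$, and hence $w(\xi)|q_1(\xi)|\le Cs\br\xi^{-N-3}$. Since $\deg q_1<n$, Lagrange's formula and \eqref{der} give
\[
|q_1(z)|\le\frac{|P_n(z)|}{|\im z|}\sum_{\xi\in X_n}\frac{Cs^{N+1}}{\br\xi^2}\le\frac{Cs^{N+2}|P_n(z)|}{|\im z|}.
\]
This proves \eqref{maj}.

If $\deg p<n$, the polynomial $q(x)=1-(x-z)p(x)$ satisfies $q(z)=1$ and $w(x)|q(x)|\le\br z\br x\|k_z-p\|_w$. Therefore
\begin{equation}\label{Elow}
1/E_n(k_z)\le C_z\bigl(1+s^{N+2}|P_n(z)|\bigr).
\end{equation}
By Lemma~\ref{lm4}, $|P_n(i)|\le e^{Cs}$. The first assertion of Lemma~\ref{lm3} follows.

\subsection{}
From now on, $n$ runs through a subsequence on which $\sigma_n\to\infty$. If $X_n$ does not meet $(-1,1)$, then \eqref{low} gives
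\[
e^{\sigma_n/4}\le\prod_{\xi\in X_n}\Bigl(1-\frac1{4\xi^2}\Bigr)^{-1}=\frac{P_n(0)^2}{P_n(\frac12)P_n(-\frac12)}\le Cs^{2N+2}.
\]
This is impossible for large $n$, so there is a point $\xi_0\in X_n\cap(-1,1)$. By \eqref{adm} and Lemma~\ref{lm5}, $|A(X_n)|\le Cs$. Lemma~\ref{lm6}, with $J\subset[-1,1]$ of length $1$, now gives $|P_n'(\xi_0)|\le Cs^3$. Using \eqref{adm} for $\xi_0$ once more, we obtain
\begin{equation}\label{up}
w(x)|P_n(x)|\le Cs^{N+3}\br x^{N+1},\qquad x\in\R .
\end{equation}

\subsection{}
The functions $u_n=\sigma_n^{-1}\log|P_n|$ are subharmonic in $\C$, harmonic off $\R$, and symmetric about $\R$. By Lemma~\ref{lm4}, $u_n(z)\le C\br z^2$. By \eqref{up}, $u_n\le o(1)$ uniformly on compact subsets of $\R$. The two-constants theorem in half-discs and \eqref{low} give, for each $R$,
\begin{equation}\label{two}
\sigma_n^{-1}\log|\im z|-o(1)\le u_n(z)\le o(1)+C_R|\im z|,\qquad|z|\le R .
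\end{equation}
Thus the $u_n$ form a normal family in the upper half-plane. Each limit function is non-negative, harmonic, and vanishes continuously on $\R$, so it is a multiple of $\im z$. The multiple is $1$, because
\[
\frac{\partial u_n}{\partial y}(i)=\frac1{\sigma_n}\sum_{\xi\in X_n}\frac1{1+\xi^2}=1 .
\]
Hence
\begin{equation}\label{lim}
\sigma_n^{-1}\log|P_n(z)|\to|\im z|
\end{equation}
locally uniformly off $\R$. By \eqref{two}, the convergence also holds in $L^1_{\rm loc}(\C)$, and the positive parts converge locally uniformly in $\C$. Taking Laplacians, we find that $\sigma_n^{-1}\sum_{\xi\in X_n}\delta_\xi$ converges vaguely to $dx/\pi$. This is the first relation in \eqref{main}.

\subsection{}
For large $n$ we can therefore choose $\xi_j\in X_n\cap[3j,3j+1]$ for $j=1,\dots,N+1$. Put $R_n(z)=P_n(z)/\prod_j(z-\xi_j)$. Then
\begin{equation}\label{R}
\|R_n\|_w\le Cs^{N+6}.
\end{equation}
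At distance at least $1$ from all the $\xi_j$, this bound follows from \eqref{up}. If $|x-\xi_j|<1$, then $|R_n(x)|$ is at most the maximum of $|P_n'|$ on $[\xi_j-1,\xi_j+1]$. That maximum is $O(s^{N+6})$ by \eqref{up} and Lemma~\ref{lm6}.

The polynomial $(1-R_n(x)/R_n(z))/(x-z)$ in $x$ has degree less than $n$. Using it to approximate $k_z$, we get
\begin{equation}\label{Eup}
E_n(k_z)\le\frac{Cs^{N+6}\br z^{N+1}}{|\im z|\,|P_n(z)|},\qquad z\notin\R .
\end{equation}
The second relation in \eqref{main} follows from \eqref{Elow}, \eqref{lim} and \eqref{Eup}. This completes the proof of Lemma~\ref{lm3}.

\section{Proof of Theorem \ref{th2}}

By Theorem~\ref{th1}, $\sigma=\sigma_n\to\infty$, so all the estimates of Section~\ref{s4} hold for large $n$. We normalize $w$ by $\max w=1$ and fix $\varepsilon\in(0,1/4)$.

\subsection{}
We begin with the lower bound. Choose a non-degenerate interval $J$ on which $w\ge1-\varepsilon$, and put $\lambda=(1+\varepsilon)\sigma$. Let $f_n\in\mathcal F_r$ be the Euler spline, that is, the periodic $r$-fold integral of $\operatorname{sign}\sin\lambda x$ with mean zero. It takes its extreme values $\pm K_r\lambda^{-r}$ alternately, at points spaced $\pi/\lambda$ apart.

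Suppose that for infinitely many $n$ there is a polynomial $p_n$ with $\deg p_n<n$ and
\[
\|f_n-p_n\|_w\le(1-\varepsilon)^2K_r\lambda^{-r}.
\]
We may take $p_n$ real. At the extreme points of $f_n$ in $J$, it then alternates in sign and has modulus at least $\varepsilon K_r\lambda^{-r}$. Let $y_n$ be an extreme point nearest to the midpoint of $J$, and put $d=|J|/3$. For large $n$ and $t\le d$, there are at least $2\lfloor\lambda t/\pi\rfloor$ zeros of $p_n$ within distance $t$ of $y_n$. Jensen's formula gives
\[
\frac1{2\pi}\int_0^{2\pi}\log|p_n(y_n+de^{i\varphi})|\,d\varphi\ge\frac{2\lambda d}\pi-O(\log\lambda).
\]
On the other hand, $\|p_n\|_w\le1$ for large $n$. By \eqref{maj} and the locally uniform convergence of the positive parts in \eqref{lim}, the same mean is at most $(2d/\pi+o(1))\sigma$. This contradicts the choice of $\lambda$. Hence
\begin{equation}\label{jlow}
\liminf_{n\to\infty}\sigma_n^r\sup_{f\in\mathcal F_r}E_n(f)\ge\frac{(1-\varepsilon)^2K_r}{(1+\varepsilon)^r}.
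\end{equation}

\subsection{}
For the upper bound we need \eqref{Eup} close to the real axis. Choose $R\ge3$ so that
\begin{equation}\label{Rch}
(96\br x^2)^rw(x)\le1,\qquad|x|\ge R-2 .
\end{equation}
Put $\theta(x)=1-\varepsilon$ for $|x|\le R$ and $\theta(x)=1/(3\br x^2)$ otherwise. We claim that, for large $n$,
\begin{equation}\label{near}
E_n(k_{x+iy})\le Cs^{2N+8}\br x^{N+1}y^{-2}e^{-\theta(x)\sigma|y|},\qquad x\in\R,\ 0<|y|\le1 .
\end{equation}

By \eqref{low}, the harmonic function $\psi_n(z)=\log|Cs^{N+2}P_n(z+i/s)|$ is positive in the upper half-plane for a suitable $C$. Therefore
\[
\psi_n(x+iy)=y\int_{\R\cup\{\infty\}}\frac{1+t^2}{(x-t)^2+y^2}\,dm_n(t)
\]
with a finite positive measure $m_n$. By \eqref{lim} and the uniqueness of this representation, $m_n/\sigma$ converges weakly to the unit mass at $\infty$.

For $0<y\le1$, the integrand is at least $1/(2\br x^2)$. If also $|x|\le R$, it is at least $1-\varepsilon/2$ in a fixed neighbourhood of $t=\infty$. Thus, for large $n$,
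\[
\psi_n(x+iy)\ge\theta(x)\sigma y,\qquad x\in\R,\ 0<y\le1 .
\]
Using this for $|y|>1/s$ and \eqref{low} for $|y|\le1/s$, we obtain
\[
|P_n(x+iy)|\ge cs^{-N-2}|y|\,e^{\theta(x)\sigma|y|},\qquad0<|y|\le1 .
\]
Now \eqref{near} follows from \eqref{Eup}.

\subsection{}
Let $f\in\mathcal F_r$. All the estimates below are uniform in $f$. After subtracting a polynomial of degree less than $r$, we have $|f(x)|\le|x|^r$. Fix a smooth function $\chi\ge0$ supported in $(-1,1)$ with $\sum_{j\in\mathbb Z}\chi(x-j)=1$. For integers $|j|\le\sigma^{1/4}$, put
\[
\lambda_j=(1-2\varepsilon)\sigma\quad\text{if }|j|\le R-1,\qquad
\lambda_j=\frac\sigma{24\br j^2}\quad\text{otherwise}.
\]
Let $g_j$ be the function given by Theorem~\ref{thd} for $\lambda=\lambda_j$, and set
\[
F(x)=\sum_{|j|\le\sigma^{1/4}}\chi(x-j)g_j(x).
\]
If $|x-j|<1$, then $w(x)|f(x)-g_j(x)|\le K_r((1-2\varepsilon)\sigma)^{-r}$. For $|j|>R-1$ this follows from \eqref{Rch} and $\br j\le2\br x$. The omitted indices affect only the region $|x|\ge\sigma^{1/4}-1$, where $w|f|=o(\sigma^{-r})$. Therefore
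\begin{equation}\label{fF}
\|f-F\|_w\le K_r\bigl((1-2\varepsilon)\sigma\bigr)^{-r}+o(\sigma^{-r}).
\end{equation}

It remains to approximate $F$. For an integer $l\ge2$, multiply $\sum_{\nu\le l}\chi^{(\nu)}(x)(iy)^\nu/\nu!$ by a smooth cut-off in $y$. This gives an extension $\tilde\chi$ of $\chi$ that is supported in the square $|x|,|y|\le1$ and satisfies $|\bar\partial\tilde\chi|\le C_l|y|^l$. By the Cauchy--Pompeiu formula,
\[
\chi(\cdot-j)\,g_j=\frac1\pi\iint_\C\bar\partial\tilde\chi(z-j)\,g_j(z)\,k_z\,dx\,dy,\qquad z=x+iy .
\]
The integral converges in the uniform norm on $\R$, so the seminorm $E_n$ may be estimated under the integral sign.

For large $n$ we have $\lambda_j\ge1$, and so $|g_j(x)|\le C\br x^r$ on $\R$. The Phragm\'en--Lindel\"of principle gives $|g_j(z)|\le C\br z^re^{\lambda_j|y|}$. Also $\theta(x)\sigma-\lambda_j\ge c\sigma^{1/2}$ for $|x-j|\le1$. Hence, by \eqref{near},
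\[
E_n(F)\le C_l\,\sigma^{\gamma}\int_0^1y^{l-2}e^{-c\sigma^{1/2}y}\,dy\le C_l'\,\sigma^{\gamma-(l-1)/2},
\]
where $\gamma$ depends only on $N$ and $r$. For large $l$ this is $o(\sigma^{-r})$. Together with \eqref{fF}, it gives
\[
\limsup_{n\to\infty}\sigma_n^r\sup_{f\in\mathcal F_r}E_n(f)\le\frac{K_r}{(1-2\varepsilon)^r}.
\]
Letting $\varepsilon\to0$ here and in \eqref{jlow} proves Theorem~\ref{th2}.

\section{Proof of Corollaries \ref{cor2} and \ref{cor3}}

\subsection{}
In the setting of Corollary~\ref{cor2}, $s_n$ is bounded by Theorem~\ref{th1}, and $A(X_n)$ is bounded by \eqref{bal}. By Lemma~\ref{lm4}, the polynomials $P_n$ are locally uniformly bounded in $\C$. A subsequence converges to a real entire function $P$ with $\max_{[-1,1]}|P|=1$. By Hurwitz's theorem, its zeros are exactly the points $x_m$,and they are simple. From \eqref{der},
\[
\frac1{w(x_m)|P'(x_m)|}\le C\br{x_m}^{N+1}.
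\]

Applying \eqref{adm} with $\xi=x_0$ gives $w(x)|P_n(x)|\le C\br x^{N+1}$. Hence the polynomials $P_n(x)/\prod_{j\le N}(x-x_j)$, $n>N$, which are also locally uniformly bounded, are bounded in $C^0_w$. By Theorem~\ref{thb}(b), $P$ has zero exponential type.

Multiply $P$ by a real polynomial of degree $N+3$ with simple real zeros outside $\{x_m\}$. Since $\sum\br{x_m}^{-2}<\infty$, the product has all the properties listed in Theorem~\ref{tha}.

\subsection{}
We turn to Corollary~\ref{cor3}. Let $G(z)=\log|z+\sqrt{z^2-1}|$ be the Green function of $\C\setminus[-1,1]$, and put $\tau_n=1+\int_1^ndt/a_t$. We use the known representation (see \cite{rak,st})
\begin{equation}\label{rak}
Q(x)=\int_0^\infty G(x/a_t)\,dt,\qquad x\in\R .
\end{equation}
For $x>0$ it follows from Fubini's theorem, since the integral equals
\[
\frac2\pi\int_0^xyQ'(y)\int_y^x\frac{x\,da}{a\sqrt{(x^2-a^2)(a^2-y^2)}}\,dy=\int_0^xQ'(y)\,dy .
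\]
In particular, $\int_0^1|\log a_t|\,dt<\infty$.

Suppose that $\sigma_n\to\infty$. The continuous function $U_n(z)=\int_0^nG(z/a_t)\,dt$ equals $Q$ on $[-a_n,a_n]$, is harmonic elsewhere, and is $n\log|z|+O(1)$ at infinity. By \eqref{R} and the maximum principle, $|R_n|\le Cs_n^{N+6}e^{U_n}$ in $\C$. Since $G(i/a)=\operatorname{arsinh}(1/a)\le1/a$, evaluation at $z=i$ and \eqref{lim} give
\begin{equation}\label{st}
\sigma_n\le(1+o(1))\tau_n .
\end{equation}

\subsection{}
Conversely, suppose that $\tau_n\to\infty$. Put $U=U_n-U_1$. Then $U\le Q$ on $\R$ by \eqref{rak}, and $U(i)\sim\tau_n$ because $a_t\to\infty$. Up to an additive constant, $U(z)=\int\log|z-x|\,d\mu(x)$, where $\mu$ is a measure of mass $n-1$ without atoms.

Let $p$ be a polynomial of degree $n-1$ that vanishes at the points where the distribution function of $\mu$ equals $\frac12,\frac32,\dots,n-\frac32$. Choose its leading coefficient positive and such that $|p(i)|=e^{U(i)}$. The counting function of its zeros differs from the distribution function of $\mu$ by at most $1/2$. Integration by parts then shows that
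\[
\Phi(z)=p(z)\exp\Bigl(-\int\log(z-x)\,d\mu(x)\Bigr)
\]
has argument in $[-\pi/2,\pi/2]$ in the upper half-plane. By the Herglotz representation, $|\Phi(z)|\le C|\Phi(i)|\br z^2/\im z$. As the zeros of $p$ are real, it follows that
\[
|p(x)|\le|p(x+iy)|\le C\br x^2y^{-1}e^{U(x+iy)},\qquad x\in\R,\ 0<y\le1 .
\]

The function $G$ is H\"older continuous of order $1/2$ in $\C$ and Lipschitz in $|z|\le1/2$. Treating the cases $a<2\br x$ and $a\ge2\br x$ separately, we get
\[
G\Bigl(\frac{x+iy}a\Bigr)-G\Bigl(\frac xa\Bigr)\le\frac{C\sqrt{y\br x}}a .
\]
With $y=1/(\br x\tau_n^2)$ this gives $U(x+iy)\le Q(x)+C$. Hence $w(x)|p(x)|\le C\tau_n^2\br x^3$, and \eqref{maj} yields
\[
e^{U(i)}\le C\tau_n^2\bigl(1+s_n^{N+2}|P_n(i)|\bigr).
\]
By Lemma~\ref{lm4}, this forces $\sigma_n\to\infty$. Then \eqref{lim} gives $\tau_n\le(1+o(1))\sigma_n$. Together with \eqref{st}, this proves Corollary~\ref{cor3}.

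\end{document}
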